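\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,parskip}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ed}{\mathrm{d}}
\newcommand{\WW}{\mathrm{W}}
\newcommand{\LL}{\mathrm{L}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\title[Singular minimisers in nonlinear elasticity]{Singular minimisers in three-dimensional nonlinear elasticity}
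\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct smooth, frame-indifferent, polyconvex stored energies with the single well $SO(3)$, for which the unique minimiser of a smooth Dirichlet problem is a homeomorphism whose Jacobian tends to zero at an interior point. This gives a negative answer to a question of Ball. The same construction produces minimisers whose gradient is unbounded, or bounded and discontinuous.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
This paper concerns the regularity of minimisers of the elastic energy
\begin{equation}\label{eqn energy}
\mathcal F[y]=\int_\Omega W(Dy)\dd x,
\end{equation}
where $\Omega\subset\R^3$ is a bounded domain, $y:\Omega\to\R^3$ is a deformation, and $W$ vanishes exactly on $SO(3)$. The simplest integrand of this kind is $\dist(\cdot,SO(3))^p$. For the distance to any compact set, Dolzmann, Kristensen and Zhang \cite{DKZ} (for $p=2$) and Strong \cite{Strong} (for $1<p<\infty$) proved that minimisers of the relaxed functional have gradients locally in $\mathrm{BMO}$, and gave examples where the gradient is unbounded. These integrands are not smooth, and they allow matter to interpenetrate. One might hope that singularities disappear once $W$ is smooth, strongly elliptic, and meets the physical requirements of elasticity.

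For such energies minimisers have been known to exist since the work of Ball \cite{Ball77}, but little is known about their regularity. In his list of open problems, Ball asks when they are smooth \cite[Problem 3]{Ball02}, and whether, under reasonable growth conditions, they satisfy
\begin{equation}\label{eqn jacobian bound}
\det Dy\ge c>0\quad\text{almost everywhere}
\end{equation}
\cite[Problem 6]{Ball02}. We show that Lipschitz regularity, $C^1$ regularity and \eqref{eqn jacobian bound} can each fail in the interior of the body.

Let $3<p<\infty$. We call $W:\R^{3\times3}\to[0,\infty]$ a \emph{$p$-elastic energy} if it equals $+\infty$ on $\{\det A\le0\}$ and has the following properties on $\{\det A>0\}$.
\begin{enumerate}
\item[(W1)] $W$ is smooth, and $W(RA)=W(A)$ for all $R\in SO(3)$.
\item[(W2)] $W$ is polyconvex, and $W''(A)[a\otimes b,a\otimes b]>0$ for all $a,b\ne0$.
\item[(W3)] $W=0$ on $SO(3)$, and $W(A)\gtrsim\dist(A,SO(3))^2+\dist(A,SO(3))^p$.
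\item[(W4)] $1+W(A)\approx|A|^p+|A^{-1}|^p\det A$, and $|W'(A)A^T|+|A^TW'(A)|\lesssim1+W(A)$.
\end{enumerate}
In particular $W$ blows up at least as fast as $(\det A)^{1-p/3}$ under compression. These conditions contain the hypotheses of the existence theorem of \cite{Ball77}, and the bounds on the stress used in \cite{Ball02} to derive the equilibrium equations. By \cite{Ball81}, they also force every deformation of finite energy, with the boundary values below, to be a homeomorphism. Our main result is the following.

\begin{theorem}\label{thm jacobian}
Let $3<p<\infty$. There exist a $p$-elastic energy $W$, an exponent $\alpha>1$ and a homeomorphism $y:\R^3\to\R^3$ such that:
\begin{enumerate}[(i)]
\item $y$ is $\alpha$-homogeneous, and is a smooth orientation-preserving diffeomorphism of $\R^3\setminus\{0\}$;
\item $y$ is the unique minimiser of \eqref{eqn energy} on $\Omega=B_1$ in the class $y+\WW_0^{1,1}(B_1;\R^3)$.
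\end{enumerate}
In particular $\det Dy(x)\approx|x|^{3(\alpha-1)}\to0$ as $x\to0$, so \eqref{eqn jacobian bound} fails.
\end{theorem}

The same method shows that the gradient can be unbounded, and that a bi-Lipschitz minimiser need not be $C^1$.

\begin{theorem}\label{thm gradient}
Let $3<p<\infty$. There also exist $p$-elastic energies $W$ and homeomorphisms $y$ satisfying (i) and (ii) of Theorem \ref{thm jacobian} in each of the following cases.
\begin{enumerate}[(a)]
\item $0<\alpha<1$. Then $y$ is not Lipschitz near the origin.
\item $\alpha=1$ and $y$ is not linear. Then $y$ is bi-Lipschitz, but $Dy$ is discontinuous at the origin.
\end{enumerate}
\end{theorem}

In both theorems the boundary values can be taken as close to the identity in $C^2$ as we wish, with $W$ depending on this choice. The energies are anisotropic, and the one in Theorem \ref{thm jacobian} is not the sum of an everywhere finite integrand and a function of the determinant. We do not know whether \eqref{eqn jacobian bound} holds under either of these extra restrictions.

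Let us compare with earlier examples. Singular minimisers of smooth uniformly convex functionals, for maps $\R^n\to\R^N$, go back to Ne\v cas \cite{Necas}. \v Sver\'ak and Yan \cite{SY} found non-Lipschitz ones for $(n,N)=(3,5)$ and $(4,3)$, and Mooney and Savin \cite{MS} found a Lipschitz one which is not $C^1$ for $(n,N)=(3,2)$. Recently Guerra and Tione \cite{GT} gave a Lipschitz example for a strongly polyconvex functional with $(n,N)=(2,6)$. None of these constructions imposes frame-indifference. Within elasticity, the classical singular solutions have other causes: subcritical growth for cavitation \cite{Ball82}, a corner of the boundary in \cite{FHM}, and a double covering for the planar equilibrium with vanishing Jacobian in \cite{BOP}.

The core of the proof is a counterexample for geometrically linear elasticity, where the energy depends only on $Eu=\frac12(Du+Du^T)$. Such functionals also describe slow steady flows of non-Newtonian fluids. Partial regularity is known for them (see \cite{FS}), but to our knowledge no singular minimiser was known in three dimensions. We write $\Sym$ for the symmetric $3\times3$ matrices and $\Sym_0$ for the trace-free ones.

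\begin{theorem}\label{thm linear}
There exist smooth uniformly convex functions $G:\Sym_0\to\R$ and $F:\Sym\to\R$, with bounded second derivatives, such that the following hold in $\R^3$.
\begin{enumerate}[(i)]
\item The system $\Div G'(Eu)+D\pi=0$, $\Div u=0$ has a weak solution for which $u$ is Lipschitz but not $C^1$.
\item The functional $\int F(Ev)\dd x$ has a local minimiser with $Ev\notin\LL^\infty_{\mathrm{loc}}$.
\end{enumerate}
\end{theorem}

Adding a small multiple of the null Lagrangian $(\tr A)^2-\tr(A^2)$ to $F(\sym A)$ gives a uniformly convex function on $\R^{3\times3}$. So (ii) also lowers the dimensions in the result of \cite{SY} quoted above to $(n,N)=(3,3)$.

As in \cite{SY,MS,Strong}, we choose the map and its stress first, and recover the integrand from a supporting inequality between pairs of points. We start from an axisymmetric field for which this inequality degenerates near the axis, and repair it there with a second field. The idea of letting one component compensate for another near an axis is due to Mooney and Savin \cite{MS}. The new difficulty is that the stress must be symmetric, so the components cannot be designed separately. This is dealt with in Section \ref{sec linear}, where we also make the solution incompressible and prove a non-degeneracy property.

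Incompressibility leaves the pressure free to drift like $\log|x|$. In a slightly compressible material this drift produces a displacement $x\log|x|$, superposed on a $1$-homogeneous map, which is the shape of Strong's counterexample for the distance functional \cite[Theorem 1.3]{Strong}. At finite strain it becomes a power law, as we show in Section \ref{sec nonlinear}. Finally, in Section \ref{sec minimal} we prove that these equilibria are global minimisers, and obtain Theorem \ref{thm jacobian} by passing to the inverse deformation.

\section{Preliminaries}
\subsection{Notation}
We write $A:B$ and $|A|$ for the Euclidean inner product and norm of matrices, and $\sym A$, $\dev A$ for the symmetric and trace-free parts. The divergence of a matrix field is taken row by row. The symbols $\lesssim$ and $\approx$ denote inequalities up to positive constants, and $r=|x|$.

Homogeneous means positively homogeneous. Unless stated otherwise, homogeneous fields are smooth on $\R^3\setminus\{0\}$, and we identify them with their restrictions to $S^2$. A $(-2)$-homogeneous vector field $Y$ has the same flux through all spheres about the origin, so
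\begin{equation}\label{eqn parts}
\int_{S^2}\Div Y=0.
\end{equation}
For a $1$-homogeneous vector field $u$ we define the symmetric matrix $T_u=\sum_jx_jD^2u_j$. Since $D^2u_j\,x=0$, for every vector $X$ we have
\begin{equation}\label{eqn T}
2(\p_XEu)x=T_uX,\qquad(\p_XEu)x\cdot x=0.
\end{equation}

We write $x=(x',t)\in\R^2\times\R$. A prime on a vector or matrix denotes its horizontal part, consisting of the entries with indices in $\{1,2\}$, and we abbreviate $(Eu)'$ to $E'u$. Planar vectors and matrices are extended by zero to three dimensions. On $\{t>0\}$ a homogeneous field is determined by its values on the plane $\{t=1\}$, where we use the coordinate $z=x'/t\in\R^2$.

Let $\cG\subset O(3)$ be the group generated by the rotation through $2\pi/3$ about the $t$-axis and the reflection $x_2\mapsto-x_2$. Scalar, vector and matrix fields are called \emph{invariant} if, respectively, $f(Rx)=f(x)$, $u(Rx)=Ru(x)$ and $\sigma(Rx)=R\sigma(x)R^T$ for all $R\in\cG$. A function of a matrix is invariant if it is unchanged under conjugation by $\cG$. The only purpose of this symmetry is to remove the infinitesimal rigid motions of the plane: on an annulus about the origin, every invariant vector field is $\LL^2$-orthogonal to them.

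\subsection{The supporting inequality}
Let $u$ be a $1$-homogeneous vector field, and let $\sigma$ be a $0$-homogeneous symmetric matrix field with $\Div\sigma=0$. We call $(u,\sigma)$ a \emph{hyperelastic pair} if the one-form $\sigma:\ed Eu$ on $S^2$ equals $\ed f$ for some function $f$. In this case we set
$$\cB(x,\bar x)=f(\bar x)-f(x)-\sigma(x):(Eu(\bar x)-Eu(x)),\qquad x,\bar x\in S^2.$$
As a function of $\bar x$, this vanishes together with its differential at $\bar x=x$. The pair is \emph{strict} if $\cB(x,\bar x)\gtrsim|x-\bar x|^2$. The next lemma is a variant of the extension arguments in \cite{SY,MS}.

\begin{lemma}\label{lem extension}
Let $(u,\sigma)$ be an invariant strict hyperelastic pair with $\Div u=0$, and let $\gamma>0$. Then $Eu:S^2\to\Sym_0$ is an embedding, whose image we denote by $K$. Moreover, there is a smooth invariant convex function $H:\Sym_0\to[0,\infty)$ such that:
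\begin{enumerate}[(i)]
\item $H(0)=0$, the derivatives $H'$ and $H''$ are bounded, and $H''>0$ on $K$;
\item $G(e)=\gamma|e|^2+H(e)$ satisfies $G'(Eu)=\Lambda\dev\sigma+\sigma_*$ for constants $\Lambda>0$ and $\sigma_*\in\Sym_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Adding $\cB(x,\bar x)$ and $\cB(\bar x,x)$ gives
$$(\sigma(x)-\sigma(\bar x)):(Eu(x)-Eu(\bar x))\gtrsim|x-\bar x|^2.$$
Hence $|Eu(x)-Eu(\bar x)|\gtrsim|x-\bar x|$, and $Eu$ is an embedding. After multiplying $\sigma$ and $f$ by a constant $\Lambda$, we may assume $\cB(x,\bar x)\ge(\gamma+1)|Eu(x)-Eu(\bar x)|^2$. Since $\ed f=\dev\sigma:\ed Eu$, there is a smooth function $H_1$ near $K$ with
$$H_1(Eu)=f-\gamma|Eu|^2,\qquad H_1'(Eu)=\dev\sigma-2\gamma Eu.$$
It satisfies
\begin{equation}\label{eqn support}
H_1(\bar e)-H_1(e)-H_1'(e):(\bar e-e)\ge|\bar e-e|^2\qquad\text{for }e,\bar e\in K.
\end{equation}
Thus $H_1''$ is positive definite on the tangent planes of $K$. After adding a large multiple of $\dist(\cdot,K)^2$, we have $H_1''>0$ near $K$. On a sufficiently small closed neighbourhood $\mathcal U$ of $K$, the function $H_1$ then lies above each of its tangent planes. For nearby points this follows from the positivity of $H_1''$, and for the other pairs it follows from \eqref{eqn support} by continuity.

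The supremum $H_2$ of these tangent planes is convex and Lipschitz, and equals $H_1$ on $\mathcal U$. Let $\chi$ be a cut-off supported in the interior of $\mathcal U$ and equal to one near $K$, and let $H_3$ be a fine mollification of $H_2$. Then $\chi H_2+(1-\chi)H_3$ is smooth and convex, because it is $C^2$-close to $H_1$ on the support of $\chi$ and equals $H_3$ elsewhere. We obtain $H$ by averaging this function over $\cG$ and subtracting the tangent plane at $0$.
\end{proof}

\subsection{Two linear equations in the plane}
\begin{lemma}\label{lem hyperbolic}
Let $\mathcal P_0$ be a product of three derivatives in pairwise independent constant directions of $\R^2$. Let $\mathcal P_1$ be a differential operator of order at most three with smooth real coefficients. If $\lambda$ is sufficiently large, then for every $g\in C^\infty(\R^2)$ there is $k\in C^\infty(\R^2)$ with $(\lambda\mathcal P_0+\mathcal P_1)k=g$ on $\{|z|\le3\}$.
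\end{lemma}
\begin{proof}
Cut off $g$ and the coefficients of $\mathcal P_1$ outside the disc. For large $\lambda$, the operator $\mathcal P_0+\lambda^{-1}\mathcal P_1$ is strictly hyperbolic with respect to a fixed family of parallel lines which are non-characteristic for $\mathcal P_0$. The Cauchy problem with zero data on one of these lines has a smooth solution, see \cite[Section 23.2]{Hormander}.
\end{proof}

\begin{lemma}\label{lem divergence}
Let $\cA=\{2<|z|<5\}$. There is a linear operator $\mathcal R$ from invariant vector fields on $\cA$ to invariant symmetric $2\times2$ matrix fields, such that $\Div\mathcal Rg=g$ and $\mathcal R$ is bounded from $\WW_0^{j,2}(\cA)$ to $\WW_0^{j+1,2}(\cA)$ for every integer $j\ge0$.
\end{lemma}
\begin{proof}
The Bogovski\u{\i} operator inverts the divergence on scalar functions of mean zero, with these mapping properties \cite[Section III.3]{Galdi}. Applying it to each component of $g$ gives a matrix field $M$ with $\Div M=g$. Since $\int(M_{12}-M_{21})=\int(z_1g_2-z_2g_1)=0$, a second application gives $b\in\WW_0^{j+2,2}$ with $\Div b=M_{12}-M_{21}$. Subtracting $(-\p_2b_i,\p_1b_i)$ from the $i$-th row of $M$ makes it symmetric without changing its divergence. Finally we average over $\cG$.
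\end{proof}

\subsection{Null Lagrangians with a weight}
\begin{lemma}\label{lem weight}
Let $p>3$ and $|\beta|<3-9/p$, and let $\mathcal M$ be a minor of order $k\in\{2,3\}$. For every compactly supported $\varphi\in\WW^{1,p}(\R^3;\R^3)$,
$$\left|\int r^\beta\mathcal M(D\varphi)\dd x\right|\le C|\beta|\int r^\beta|D\varphi|^k\dd x,$$
where $C$ is an absolute constant.
\end{lemma}
\begin{proof}
As $r^\beta\in\LL_{\mathrm{loc}}^{p/(p-k)}$, we may assume that $\varphi$ is smooth. Write $\mathcal M(D\varphi)\dd x=\ed\varphi_i\wedge\omega$, where $\omega$ is a closed two-form with $|\omega|\lesssim|D\varphi|^{k-1}$. Let $c_\rho$ be the mean of $\varphi_i$ on $\p B_\rho$. Stokes' theorem gives
$$I(\rho):=\int_{B_\rho}\mathcal M(D\varphi)\dd x=\int_{\p B_\rho}(\varphi_i-c_\rho)\,\omega.$$
So $I$ vanishes for large $\rho$, and $|I(\rho)|\le C\rho\int_{\p B_\rho}|D\varphi|^k$ by the H\"older and Poincar\'e inequalities on the sphere. The claim follows, since $\int r^\beta\mathcal M(D\varphi)\dd x=-\beta\int_0^\infty\rho^{\beta-1}I(\rho)\dd\rho$.
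\end{proof}

\section{Counterexample in the geometrically linear case}\label{sec linear}
\subsection{An axisymmetric pair}
Write $s=|x'|$, $e_s=x'/s$ and $\xi=t/s$. Fix an even function $P\in C_c^\infty(-2,2)$ which equals one on $[-1,1]$ and is non-increasing on $[0,\infty)$. Fix also an even function $m\in C_c^\infty(\R)$ with $m>0$ on $(-1,1)$, $m=0$ on $[1,20]$, $m\le0$ on $[20,\infty)$, and
\begin{equation}\label{eqn moments}
\int_0^1a\,m(a)\dd a=\frac12,\qquad\int_{20}^\infty a\,m(a)\dd a=-1,\qquad\int_0^\infty\frac{m'(a)}a\dd a=0.
\end{equation}
The last condition can be arranged as follows. Adding a bump of height one supported in $\rho<|a|<2\rho$ raises the last integral by an amount of order $1/\rho$. Adding a bump of height one and width $\rho$ which decreases in $|a|$ lowers it by a comparable amount. Both change the first integral by $O(\rho^2)$. So we may take $\rho$ small, renormalise on $(-1,1)$, and form a convex combination.

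Define
$$U(\xi)=-\int_\xi^\infty a\,m(a)\dd a,\qquad V(\xi)=-\int_0^\xi m(a)\dd a,$$
$$Q(\xi)=\xi P(\xi)-2\int_0^\xi P(a)\dd a,\qquad P_0(\xi)=\int_0^\xi\frac{P'(a)}a\dd a,$$
and, with $I'=\mathrm{diag}(1,1,0)$,
$$\phi=sU(\xi)+tV(\xi),\qquad\sigma_0=P_0I'+P(e_s\otimes e_3+e_3\otimes e_s)+Q\,e_3\otimes e_3.$$
The function $U$ is even and non-negative, with $U\ge\frac12$ on $[-1,1]$, while $V,Q,P_0$ are odd. For large $|\xi|$ we have $U=P=0$, and $V,Q,P_0$ are locally constant. Hence $\phi$ and $\sigma_0$ are smooth away from the origin. Under $x\mapsto-x$, the function $\phi$ is even and $\sigma_0$ is odd. Since $U'=\xi m$ and $V'=-m$, we have $D\phi=Ue_s+Ve_3$.

\begin{lemma}\label{lem degenerate}
$(\phi e_3,\sigma_0)$ is a hyperelastic pair, and the associated function $\cB_0$ is non-negative. Moreover $\cB_0(x,\bar x)\ge c|x-\bar x|^2$ for some $c>0$, unless $x$ and $\bar x$ lie in the same one of the two caps $\{\xi>\frac12\}$ and $\{\xi<-\frac12\}$.
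\end{lemma}
\begin{proof}
We compute
$$s\Div\sigma_0=(P'-\xi P_0')e_s+(P-\xi P'+Q')e_3=0.$$
Also $\sigma_0:\ed E(\phi e_3)=P\,\ed U+Q\,\ed V=\ed f_0$, where $f_0'(\xi)=2m(\xi)\int_0^\xi P$. Using a bar for quantities evaluated at $\bar x$, we find
$$\cB_0(x,\bar x)=b(\xi,\bar\xi)+\tfrac12P(\xi)U(\bar\xi)|e_s-\bar e_s|^2,$$
where
$$b(\xi,\bar\xi)=\int_\xi^{\bar\xi}m(a)L(\xi,a)\dd a,\qquad L(\xi,a)=\int_\xi^a\big(2P(\rho)-P(\xi)\big)\dd\rho.$$
This is checked by differentiating in $\bar\xi$. At the poles we may give $\xi$ any sufficiently large finite value of the right sign.

We claim that $b\ge0$, with strict inequality if the open interval between $\xi$ and $\bar\xi$ meets $(-1,1)$. By symmetry we may assume $\xi<\bar\xi$. Let $\xi<a<\bar\xi$ with $m(a)\ne0$.
\begin{itemize}
\item If $a\le-20$, then $L(\xi,a)=0$.
\item If $|a|<1$, then $P\ge P(\xi)$ on $[\xi,a]$, so $L(\xi,a)\ge\int_\xi^aP>0$.
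\item If $a\ge20$ and $\xi\ge0$, then $L(\xi,a)\le P(\xi)\big(2(2-\xi)_+-(a-\xi)\big)\le0$.
\end{itemize}
In each case $m(a)L(\xi,a)\ge0$. This proves the claim unless $\xi<0$ and $\bar\xi>20$. In that case $L(\xi,a)\ge a$ on $(0,1)$ and $L(\xi,a)\le8$ for all $a>\xi$, so \eqref{eqn moments} gives $b\ge\frac12-\frac8{20}>0$.

If $|\xi|,|\bar\xi|\le\frac34$ then $L(\xi,a)=a-\xi$, and so $\cB_0\gtrsim|\xi-\bar\xi|^2+|e_s-\bar e_s|^2$. The pairs which do not lie in a common cap form a compact set, on which $\cB_0>0$ off the diagonal. The last assertion follows.
\end{proof}

The third condition in \eqref{eqn moments} lets us cancel $\p_t\phi$ by the divergence of a horizontal field. Put
$$\zeta(\xi)=\frac12\left(\xi m(\xi)-\xi^2\int_0^\xi\frac{m'(a)}a\dd a-V(\xi)\right).$$
This function is smooth, odd, locally constant for large $|\xi|$, and satisfies $2\zeta-\xi\zeta'=-V$. Therefore $\zeta(\xi)x'$ is a smooth, even, $1$-homogeneous field, and
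\begin{equation}\label{eqn zeta}
\Div(\zeta x')=-\p_t\phi.
\end{equation}

\subsection{A strict pair}
We now perturb the pair of Lemma \ref{lem degenerate}. The non-degeneracy property in the next statement will be used in Section \ref{sec nonlinear} to apply the implicit function theorem.

\begin{prop}\label{prop pair}
There is an invariant strict hyperelastic pair $(u,\sigma)$ with $\Div u=0$ and the following property. Suppose that $\psi$ and $X$ are $(-2)$-homogeneous vector fields, $\psi$ is invariant, $q$ is a $(-3)$-homogeneous function, and
\begin{equation}\label{eqn adjoint}
E\psi=\p_XEu,\qquad\Div(\p_X\sigma-qI)=0.
\end{equation}
Then $\psi=0$.
\end{prop}
\begin{proof}
Let $M=\mathrm{diag}(1,1,\mu)$ with $\mu>0$. It is enough to prove the statement with $M:Eu=0$ in place of $\Div u=0$, and $qM$ in place of $qI$. Indeed, we may then replace $u$ and $\sigma$ by
$$M^{1/2}u(M^{1/2}x)\quad\text{and}\quad M^{-1/2}\sigma(M^{1/2}x)M^{-1/2}.$$
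This preserves invariance and strictness, and transforms the conditions involving $M$ into the stated ones, with $\psi$ transforming like $u$. We will choose a large constant $\lambda$, then a small constant $\nu$, then a small constant $\tau$, and take $\mu=\tau\nu$. On the plane $\{t=1\}$ we have $|z|=1/\xi$, so the upper cap is $\{|z|<2\}$.

\underline{Step 1: A second field in the caps.} For matrix fields on this plane write
$$\{\sigma,e\}=\p_1\sigma:\p_2e-\p_2\sigma:\p_1e,$$
so that $\sigma:\ed e$ is closed exactly when $\{\sigma,e\}=0$. For functions $k,l$ of $z$, define the horizontal fields
$$\sigma[k]=(\cof D^2k)(x'/t),\qquad w[l]=t\,(-\p_2l,\p_1l)(x'/t).$$
Both are divergence free. With $k_0=(3z_1z_2^2-z_1^3)/6$ and $l_0=(z_2^3-3z_1^2z_2)/6$, we have
$$\sigma[k_0]=E'w[l_0]=\Theta:=\begin{pmatrix}z_1&-z_2\\-z_2&-z_1\end{pmatrix},\qquad\p_i\Theta:\p_j\Theta=2\delta_{ij}.$$
A direct computation gives
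$$\{\sigma[k],Ew[l_0]\}=\p_2(3\p_1^2-\p_2^2)k,\qquad\{\Theta,Ew[l]\}=\p_1(\p_1^2-3\p_2^2)l.$$
By Lemma \ref{lem hyperbolic} there is $k_1$ with $\{\sigma_0+\sigma[k_1],Ew[l_0]\}=0$ on $\{|z|\le3\}$. Averaging over $\cG$, we may take $k_1$ invariant. Let $\chi$ be a radial cut-off, equal to one on $\{|z|\le3\}$ and supported in $\{|z|<4\}$, and put
$$\hat\sigma=\sigma_0+\sigma[\chi(\lambda k_0+k_1)].$$
On $\{|z|\le3\}$ we have $\{\hat\sigma,Ew[l_0]\}=0$, and the operator $l\mapsto\{\hat\sigma,Ew[l]\}$ has the form $\lambda\mathcal P_0+\mathcal P_1$ of Lemma \ref{lem hyperbolic}. So for large $\lambda$ there is $l_1$ such that $w_1=\zeta x'+w[\chi l_1]$ satisfies $\{\hat\sigma,Ew_1\}=0$ on this disc. Again we may take $w_1$ invariant. Now set
$$w=w[\chi l_0]+\nu w_1,\qquad u=\phi e_3+\tau w.$$
For $|z|\ge4$ we have $\hat\sigma=\sigma_0$ and $w=\nu\zeta x'$. Hence these fields extend smoothly to $\R^3\setminus\{0\}$, with $\hat\sigma$ odd and $w$ even. By \eqref{eqn zeta},
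$$M:Eu=\tau\Div w+\mu\,\p_t\phi=0.$$
On the disc $\{|z|\le3\}$ we have
\begin{equation}\label{eqn sizes}
\|\hat\sigma-\lambda\Theta\|_{C^1}\le C,\qquad\|w-w[l_0]\|_{C^2}\le C_\lambda\nu.
\end{equation}
Here and below $C$ is independent of $\lambda,\nu,\tau$, while $C_\lambda$ may depend on $\lambda$ only.

We claim that, for small $\tau$, the horizontal block $T_u'$ is invertible on $\{|z|\ge2\}$, with inverse bounded in each $C^j(\overline\cA)$ uniformly in $\tau$. In the radial and angular directions, $T'_{\phi e_3}$ has eigenvalues $-\xi^3m$ and $\xi U$. These do not vanish for $0<\xi<1$, which proves the claim on $\overline\cA$. For $|z|\ge4$ the eigenvalues of $T'_u$ are
$$-\xi^3m+\tau\nu\xi^2\zeta''\qquad\text{and}\qquad\xi U-\tau\nu\xi\zeta'.$$
They are non-zero for small $\tau$, because $\zeta''$ is odd and hence $O(\xi)$.

\underline{Step 2: Correcting the stress.} Since $\hat\sigma-\sigma_0$ is horizontal,
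$$\hat\sigma:\ed Eu=\ed f_0+\tau\,\hat\sigma:\ed Ew.$$
The form $\hat\sigma:\ed Ew$ is closed on $\{|z|\le3\}$. On the equatorial band $\{|\xi|\le\frac14\}$ it is invariant under all orthogonal maps of $x'$, so it is a function of $\xi$ times $\ed\xi$. We can therefore write
$$\hat\sigma:\ed Ew=\ed f_1+\omega,$$
where $f_1$ is even and invariant, and $\omega$ is supported in $\{3\le|z|\le4\}$ and its antipodal image.

To remove $\omega$, let $\Sigma(z)$ be a symmetric $2\times2$ matrix field. Put $a=-\frac13\Div\Sigma$, $\hat x=x/t$ and
$$\sigma_1=\Sigma+a\otimes\hat x+\hat x\otimes a-\tfrac12(\Div a)\,\hat x\otimes\hat x,$$
where $\Div\Sigma$ and $\Div a$ are taken in $z$. This is a $0$-homogeneous symmetric field on $\{t>0\}$. It is divergence free, because $\Div\hat x=2/t$, $\p_a\hat x=a/t$, and $\p_{\hat x}$ annihilates $0$-homogeneous fields. By \eqref{eqn T}, on $\{t=1\}$ we have
$$\sigma_1:\p_iEu=\tau\,\Sigma:\p_iE'w-\tfrac13(T'_u\Div\Sigma)_i,\qquad i=1,2.$$
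Identifying one-forms on the plane with vectors, we see that $\sigma_1:\ed Eu=-\tau\omega$ holds provided
$$\Sigma=3\tau\,\mathcal R\Big((T'_u)^{-1}(\omega+\Sigma:\ed E'w)\Big).$$
By Lemma \ref{lem divergence}, for small $\tau$ the right-hand side is a contraction on the invariant fields in $\WW_0^{1,2}(\cA)$. Iterating the equation shows that the fixed point lies in every $\WW_0^{j,2}(\cA)$, with norm $O(\tau)$. So its extension by zero is smooth. We extend $\sigma_1$ as an odd field and put $\sigma=\hat\sigma+\sigma_1$. Then $(u,\sigma)$ is an invariant hyperelastic pair, with $f=f_0+\tau f_1$.

\underline{Step 3: Strictness.} As a function of $\bar x$, the difference $\cB-\cB_0$ is $O(\tau)$ in $C^2(S^2)$, and vanishes together with its differential at $\bar x=x$. Hence it is $O(\tau)|x-\bar x|^2$. By Lemma \ref{lem degenerate}, this gives the required lower bound for small $\tau$, unless both points lie in the same cap.

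By parity it remains to consider points $z,\bar z$ of the disc $\{|z|\le2\}$, where $\sigma_1=0$ and $\omega=0$. With $z_\rho=z+\rho(\bar z-z)$, the estimates \eqref{eqn sizes} give
$$\frac{\cB-\cB_0}{\tau}=\int_0^1\big(\hat\sigma(z_\rho)-\hat\sigma(z)\big):\frac{\ed}{\ed\rho}Ew(z_\rho)\dd\rho\ge(\lambda-C-C_\lambda\nu)|z-\bar z|^2.$$
Since $\cB_0\ge0$, the pair is strict if $\lambda$ is large and $\nu$ is small.

\underline{Step 4: Non-degeneracy outside the caps.} Let $\psi,X,q$ satisfy \eqref{eqn adjoint} with $qM$ in place of $qI$. By parity it is enough to show that $\psi=0$ on $\{t>0\}$. There we may assume that $X$ is horizontal, since adding a multiple of $x$ to $X$ changes neither equation.

By homogeneity and \eqref{eqn T}, $-2\psi\cdot x=(E\psi)x\cdot x=0$. It follows that $2(E\psi)x=-3\psi$, and so
\begin{equation}\label{eqn psi}
3\psi=-T_uX.
\end{equation}
On $\{|z|\ge2\}$ this gives $X=-3(T'_u)^{-1}\psi'$. The horizontal part of the first equation in \eqref{eqn adjoint} becomes
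$$E'\psi=\tau\,\p_XE'w=\tau\,\Gamma(z)\psi',$$
where $\Gamma$ is smooth, and bounded on $\cA$ uniformly in $\tau$. As $\psi'$ is invariant, Korn's inequality yields
$$\|\psi'\|_{\LL^2(\cA)}\lesssim\|E'\psi\|_{\LL^2(\cA)}\lesssim\tau\|\psi'\|_{\LL^2(\cA)}.$$
So $\psi'=0$ on $\cA$ if $\tau$ is small. The second derivatives of $\psi'$ in $z$ are linear combinations of first derivatives of $E'\psi$, so locally $|D^2\psi'|\lesssim|\psi'|+|D\psi'|$. Gr\"onwall's inequality along rays now shows that $\psi'=0$ on all of $\{|z|\ge2\}$. Hence $X$ and $\psi$ vanish there. Then $q$ is constant on the cone over this set, so it vanishes there too by homogeneity.

\underline{Step 5: Non-degeneracy in the caps.} The field $Y=t^3(\p_X\sigma-qM)\psi$ is $(-2)$-homogeneous. On $\{t=1\}$ it has compact support and satisfies $\p_tY_3=-\Div_z(Y_3z)$. Hence $\Div Y$ has integral zero over this plane. Using \eqref{eqn adjoint}, \eqref{eqn psi} and $M:E\psi=\p_X(M:Eu)=0$, we obtain
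$$\int_{|z|\le2}\p_X\sigma:\p_XEu-(\p_X\sigma)e_3\cdot T_uX-3\mu q\psi_3\dd z=0.$$
The contributions of $\phi e_3$ to the first two terms cancel, as both equal $(\p_X\sigma)e_3\cdot D^2\phi\,X$. On this disc $\sigma=\hat\sigma$ and $\sigma e_3=\sigma_0e_3$. Dividing by $\tau$, we are left with
\begin{equation}\label{eqn cap}
\int_{|z|\le2}\p_X\hat\sigma:\p_XEw-(\p_X\sigma_0)e_3\cdot T_wX\dd z=3\nu\int_{|z|\le2}q\psi_3\dd z.
\end{equation}
By \eqref{eqn sizes}, the left-hand side is at least $(2\lambda-C-C_\lambda\nu)\|X\|_{\LL^2}^2$.

For the right-hand side, we have $|\psi|\le C_\lambda|X|$ by \eqref{eqn psi}. The horizontal part of the second equation in \eqref{eqn adjoint} reads $D_zq=(\Div\p_X\sigma)'$, where $\p_t$ acts on $\p_X\sigma$ as $-3-z\cdot D_z$. Thus $\|D_zq\|_{\WW^{-1,2}}\le C_\lambda\|X\|_{\LL^2}$ on $\{|z|<3\}$. Since $q=0$ for $|z|\ge2$, Ne\v cas' inequality gives $\|q\|_{\LL^2}\le C_\lambda\|X\|_{\LL^2}$. So the right-hand side of \eqref{eqn cap} is at most $C_\lambda\nu\|X\|^2_{\LL^2}$. For $\lambda$ large and $\nu$ small we conclude that $X=0$, and hence $\psi=0$.
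\end{proof}

\begin{proof}[Proof of Theorem \ref{thm linear}(i)]
Apply Lemma \ref{lem extension} to the pair of Proposition \ref{prop pair}, and set $\pi=\frac\Lambda3\tr\sigma$. Then $G'(Eu)+\pi I=\Lambda\sigma+\sigma_*$ is bounded and divergence free away from the origin, hence divergence free in $\R^3$. The strain $Eu$ is $0$-homogeneous and not constant, so it is discontinuous at the origin.
\end{proof}

\section{Homogeneous equilibria in the nonlinear case}\label{sec nonlinear}
From now on we fix $p>3$ and put $\gamma=p/3$. We denote by $u_0,\pi_0,G_0,H_0$ the objects in the preceding proof, for this value of $\gamma$.

For $A\ne0$ define
$$N(A)=\frac32\left(\frac{A^TA}{|A|^2}-\frac13I\right)\in\Sym_0.$$
This function is smooth, $0$-homogeneous and frame-indifferent, and $N(I+Z)=\dev\sym Z+O(|Z|^2)$. Given a smooth function $H$ on $\Sym_0$ and $\ep,\delta>0$, we set
\begin{equation}\label{eqn Phi}
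\Phi(A)=3^{-p/2}|A|^p\left(1+\ep^2H\Big(\frac{N(A)}\ep\Big)\right),\qquad\Psi(A)=\Phi(A)-(\det A)^\gamma,
\end{equation}
and, for $\det A>0$,
\begin{equation}\label{eqn W0}
W_0(A)=\Psi(A)+\frac1\delta\,g(\det A),\qquad g(J)=\frac{J^\gamma-\gamma J+\gamma-1}{\gamma(\gamma-1)}.
\end{equation}
Here $\ep$ is the size of the shear strain and $1/\delta$ is the bulk modulus. The function $3^{-p/2}|A|^p-(\det A)^\gamma$ is non-negative and vanishes exactly on the conformal matrices. Expanding in the singular values, at $A=I+Z$ it equals $\gamma|\dev\sym Z|^2+O(|Z|^3)$. Consequently $\Psi_\ep(Z):=\ep^{-2}\Psi(I+\ep Z)$ extends smoothly across $\ep=0$, with
\begin{equation}\label{eqn limit}
\Psi_0(Z)=\gamma|\dev\sym Z|^2+H(\dev\sym Z).
\end{equation}

We look for equilibria of the form
\begin{equation}\label{eqn ansatz}
y(x)=r^\eta(x+\ep u(x)),\qquad\eta=\ep\delta\theta,
\end{equation}
where $u$ is $1$-homogeneous and $\theta\in\R$. Then $Dy=r^\eta A$, with
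$$A=I+\ep Z,\qquad Z=Du+\delta\theta\,(x+\ep u)\otimes\frac x{r^2}.$$
Introduce the $0$-homogeneous fields $\pi=g'(\det A)/(\ep\delta)$ and $S=\Psi_\ep'(Z)+\pi\cof A$. Since $\Psi$ is $p$-homogeneous,
$$W_0'(Dy)=\ep r^{\eta(p-1)}S+\frac{r^{\eta(p-3)}-1}{\delta(\gamma-1)}\cof Dy.$$
Using $\Div\cof Dy=0$, we see that $\Div W_0'(Dy)=0$ holds away from the origin if $(u,\pi)$ solves
\begin{equation}\label{eqn system}
\begin{cases}
\Div S+\big(\eta(p-1)S+3\theta\cof A\big)\dfrac{x}{r^2}=0,\\[2mm]
\ep^{-1}g'(\det(I+\ep Z))-\delta\pi=0.
\end{cases}
\end{equation}
This system depends smoothly on $(\ep,\delta,\theta)$ in a full neighbourhood of $0\in\R^3$. When the three parameters vanish and $H=H_0$, it reduces to
$$\Div(G_0'(\dev Eu)+\pi I)=0,\qquad\Div u=0,$$
which is solved by $(u_0,\pi_0)$. We show that this solution persists if $H$ is allowed to vary slightly.

\begin{prop}\label{prop equilibria}
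For all sufficiently small $(\ep,\delta,\theta)$, there is a smooth convex function $H\ge0$ with $H(0)=0$ for which \eqref{eqn system} has a smooth solution $(u,\pi)$, homogeneous of degrees $1$ and $0$. The derivatives $H'$ and $H''$ are bounded uniformly in the parameters, and $u\to u_0$ in $C^2(S^2)$ as $(\ep,\delta,\theta)\to0$. The same holds if $N(A)$ is replaced by $N(A^T)$ in \eqref{eqn Phi}.
\end{prop}
\begin{proof}
Regard the left-hand side of \eqref{eqn system} as a smooth map from invariant pairs $(u,\pi)\in C^{2,1/2}(S^2)\times C^{1,1/2}(S^2)$ to invariant pairs in $C^{0,1/2}(S^2)\times C^{1,1/2}(S^2)$. Its derivative at $(u_0,\pi_0)$, for zero parameters and $H=H_0$, is
$$\mathcal L(\dot u,\dot\pi)=\Big(\Div\big(G_0''(Eu_0)\dev E\dot u+\dot\pi I\big),\ \Div\dot u\Big).$$
Since $G_0''>0$, this Stokes system is elliptic in the sense of Douglis and Nirenberg \cite{DN}. So is the induced system on $S^2$, whose symbol is the restriction to covectors tangent to the sphere. Thus $\mathcal L$ is Fredholm, and the annihilator of its range is a finite-dimensional space $\mathcal N$ of smooth invariant pairs $(\psi,q)$. We extend $\psi$ and $q$ with degrees $-2$ and $-3$. Integrating by parts with \eqref{eqn parts} gives
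\begin{equation}\label{eqn cokernel}
\Div\psi=0,\qquad\Div\big(G_0''(Eu_0)E\psi-qI\big)=0.
\end{equation}

Let $\mathcal U$ be an invariant neighbourhood of $K=Eu_0(S^2)$ on which $H_0''>0$. Varying $H$ in the direction of an invariant function $\dot H\in C_c^\infty(\mathcal U)$ adds $\Div\dot H'(Eu_0)$ to the first equation. Suppose that $(\psi,q)\in\mathcal N$ annihilates all these terms, so that
$$\int_{S^2}\dot H'(Eu_0):E\psi=0.$$
By averaging, this also holds for $\dot H$ which are not invariant. Every smooth normal field along the embedded surface $K\subset\Sym_0$ is the gradient of a function vanishing on $K$. Hence $E\psi(x)$ is tangent to $K$ at $Eu_0(x)$, that is, $E\psi=\p_XEu_0$ for a smooth $(-2)$-homogeneous field $X$. But then
$$G_0''(Eu_0)E\psi=\p_X\big(G_0'(Eu_0)\big)=\Lambda\dev\p_X\sigma.$$
So \eqref{eqn cokernel} gives \eqref{eqn adjoint}, with a different scalar function in place of $q$. Proposition \ref{prop pair} yields $\psi=0$. Then $q$ is constant by \eqref{eqn cokernel}, and so $q=0$.

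It follows that there are finitely many invariant $\dot H_j\in C_c^\infty(\mathcal U)$ such that the pairs $(\Div\dot H_j'(Eu_0),0)$ span a complement of the range of $\mathcal L$. Take
$$H(e)=H_0(e)+\sum_ja_j\big(\dot H_j(e)-\dot H_j(0)-\dot H_j'(0):e\big).$$
For small $a=(a_j)$ this function is convex with $H(0)=0$ and $H'(0)=0$, so $H\ge0$. The derivative of \eqref{eqn system} with respect to $(u,\pi,a)$ is now surjective with finite-dimensional kernel. The implicit function theorem gives a solution $(u,\pi,a)$ for all small parameters, converging to $(u_0,\pi_0,0)$. The system remains elliptic at this solution, so $u$ and $\pi$ are smooth. Replacing $N(A)$ by $N(A^T)$ does not change \eqref{eqn limit}, so the same proof applies in that case.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm linear}(ii)]
Apply Proposition \ref{prop equilibria} with $\ep=0$ and small $\delta,\theta>0$, and put
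$$F(e)=\gamma|\dev e|^2+H(\dev e)+\frac{(\tr e)^2}{2\delta},\qquad v=u+\delta\theta\,x\log r.$$
Then $Dv=Z+\delta\theta(\log r)I$, so $Ev$ is unbounded. The second equation in \eqref{eqn system} reads $\tr Z=\delta\pi$, which gives $F'(Ev)=S+3\theta(\log r)I$. By the first equation this field is divergence free away from the origin, and hence in $\R^3$, as it grows only logarithmically. Since $F$ is convex, $v$ is a local minimiser.
\end{proof}

\section{Minimality and proof of the main results}\label{sec minimal}
Fix $\delta>0$ and $\theta\le0$ small enough for Proposition \ref{prop equilibria}, with $\delta\gamma(\gamma-1)<1$. Only $\ep>0$ remains to be chosen, and all constants up to the end of the proof of Proposition \ref{prop minimal} are independent of it. We can write
$$W_0(A)=\Phi(A)+h(\det A),\qquad h(J)=\kappa J^\gamma+c_1J+c_2,$$
where $\kappa=(\delta\gamma(\gamma-1))^{-1}-1>0$. So $h$ is convex and bounded below on $(0,\infty)$.

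The function $\Phi$ is convex as well. Indeed, $\ep^2H(\cdot/\ep)$ is convex, and on the bounded range of $N$ both it and its gradient are $O(\ep)$. Differentiating \eqref{eqn Phi} twice, we get $\Phi''(A)\ge(c-C\ep)|A|^{p-2}$. For small $\ep$, Taylor's formula then gives
\begin{equation}\label{eqn convex}
\Phi(A+Y)-\Phi(A)-\Phi'(A):Y\ge c\big(|A|^{p-2}|Y|^2+|Y|^p\big)
\end{equation}
for all $A,Y\in\R^{3\times3}$.

Let $y$ be given by \eqref{eqn ansatz} and Proposition \ref{prop equilibria}. It is homogeneous of degree $1+\eta\le1$, and is the composition of $x\mapsto r^\eta x$ with $\mathrm{id}+\ep u$. For small $\ep$ it is therefore a homeomorphism of $\R^3$, a smooth orientation-preserving diffeomorphism away from the origin, and belongs to $\WW^{1,p}_{\mathrm{loc}}$.

Polyconvexity was used by Zhang \cite{Zhang} to show that smooth equilibria near a natural state are minimisers. Our argument is similar in spirit, but here $Dy$ may be unbounded, and we use Lemma \ref{lem weight} to deal with this.

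\begin{prop}\label{prop minimal}
Let $\ep$ be sufficiently small, and let $\Phi$ be defined with either $N(A)$ or $N(A^T)$. Let $\Omega\subset\R^3$ be bounded and open, and let $\varphi\in\WW_0^{1,p}(\Omega;\R^3)$ satisfy $\det(Dy+D\varphi)>0$ almost everywhere. Then
$$\int_\Omega W_0(Dy+D\varphi)-W_0(Dy)\dd x\ge c\int_\Omega|D\varphi|^p\dd x.$$
\end{prop}
\begin{proof}
Write $\mathcal E=\int_\Omega r^{\eta(p-2)}|D\varphi|^2+|D\varphi|^p\dd x$. By Young's inequality, we also have $\int_\Omega r^{\eta(p-3)}|D\varphi|^3\dd x\le\mathcal E$.

The stress $W_0'(Dy)$ is $O(r^{\eta(p-1)})$ near the origin and divergence free away from it. For small $\ep$ it thus lies in $\LL^{p/(p-1)}_{\mathrm{loc}}$ and is divergence free in $\R^3$, so $\int_\Omega W_0'(Dy):D\varphi\dd x=0$. We combine this with \eqref{eqn convex}, the convexity of $h$, and the expansion
$$\det(A+Y)=\det A+\cof A:Y+A:\cof Y+\det Y.$$
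Since $|Dy|\approx r^\eta$, the result is
$$\int_\Omega W_0(Dy+D\varphi)-W_0(Dy)\dd x\ge c\,\mathcal E+\int_\Omega h'(\det Dy)\big(Dy:\cof D\varphi+\det D\varphi\big)\dd x.$$
The constant $c_1$ in $h'$ does not contribute to the last integral, because the determinant is a null Lagrangian. As $Dy=r^\eta(I+O(\ep))$, this integral equals
$$\kappa\gamma\int_\Omega r^{\eta(p-2)}\tr\cof D\varphi+r^{\eta(p-3)}\det D\varphi\dd x+O(\ep)\,\mathcal E.$$
Since $\eta=O(\ep)$, Lemma \ref{lem weight} shows that the whole expression is $O(\ep)\,\mathcal E$. For small $\ep$ it is absorbed by $c\,\mathcal E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm gradient}]
Let $\chi:[0,\infty)\to[0,\infty)$ be smooth and convex, with $\chi=0$ on $[0,2]$ and $\chi(\rho)\approx\rho^p$ for large $\rho$. With $\Phi$ as in \eqref{eqn Phi}, define
\begin{equation}\label{eqn W}
W(A)=\Phi(A)+h(\det A)+\chi(|A^{-1}|)\det A\qquad\text{for }\det A>0,
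\end{equation}
and $W=+\infty$ otherwise. We check that this is a $p$-elastic energy. Property (W1) is clear. The last term equals $J\chi(|\cof A|/J)$ with $J=\det A$, which is a convex function of $(\cof A,J)$. Thus all three terms are polyconvex, and (W2) follows from $\Phi''>0$. Property (W4) follows from the growth of $\Phi,h,\chi$ and their first derivatives, together with $\det A\lesssim1+|A|^p$. Finally,
$$W(A)\ge3^{-p/2}|A|^p-(\det A)^\gamma+\delta^{-1}g(\det A),$$
with equality on $SO(3)$. The right-hand side vanishes exactly on $SO(3)$, and is comparable to $\dist(A,SO(3))^2$ nearby. Together with (W4), this gives (W3).

Since $\eta\le0$, on $B_1$ we have $|(Dy)^{-1}|\le\sqrt3+O(\ep)\le2$. So $W(Dy)=W_0(Dy)$ there, while $W\ge W_0$ everywhere. Any competitor of finite energy lies in $\WW^{1,p}$ and has positive Jacobian almost everywhere. By Proposition \ref{prop minimal}, $y$ is the unique minimiser, and $\alpha=1+\eta$. Taking $\theta<0$ gives (a). Taking $\theta=0$ gives (b), because for small $\delta$ and $\ep$ the field $u$ is close to $u_0$, and hence not linear.
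\end{proof}

\begin{proof}[Proof of Theorem \ref{thm jacobian}]
Take $\theta<0$, and apply Proposition \ref{prop equilibria} in the version with $N(A^T)$. We obtain a function $H$ and a map of the form \eqref{eqn ansatz}, which we now call $\tilde y$. Let $\Phi$, $W_0$ and $W$ be given by \eqref{eqn Phi}, \eqref{eqn W0} and \eqref{eqn W} for this $H$, using $N(A)$. Then $W$ is a $p$-elastic energy as before, and Proposition \ref{prop minimal} applies to $\tilde y$ and the integrand $A\mapsto W_0(A^T)$. We define
$$y=\tilde y^{-1},\qquad W^*(A)=W(A^{-T})\det A\quad\text{for }\det A>0,$$
and $W^*=+\infty$ otherwise.

The function $W^*$ is again a $p$-elastic energy. It is frame-indifferent because $(RA)^{-T}=RA^{-T}$. It is polyconvex because, with $J=\det A$,
$$W^*(A)=J\,\Phi\Big(\frac{\cof A}J\Big)+J\,h\Big(\frac1J\Big)+\chi(|A|).$$
For a rank-one matrix $Y$ we have $(W^*)''(A)[Y,Y]=J\,W''(A^{-T})[\tilde Y,\tilde Y]$, where $\tilde Y=A^{-T}Y^TA^{-T}$ has rank one. This gives (W2). The expression $|A|^p+|A^{-1}|^p\det A$ is unchanged by the operation $W\mapsto W^*$, and $\det A=o(|A|^p)$ as $|A|\to\infty$, so (W4) is preserved. Since $W^*$ vanishes exactly on $SO(3)$ and is comparable to the squared distance nearby, (W3) follows as before.

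The map $y$ satisfies (i) with $\alpha=1/(1+\eta)>1$. For small $\ep$, the smooth domain $\Omega^*=y(B_1)$ lies in $B_2$, and $|(D\tilde y)^{-1}|\le2$ on it. Hence $W(D\tilde y^T)=W_0(D\tilde y^T)$ on $\Omega^*$.

Let $v\in y+\WW_0^{1,1}(B_1;\R^3)$ have finite energy. By (W4),
$$v\in\WW^{1,p}(B_1;\R^3),\qquad\det Dv>0\text{ a.e.},\qquad\int_{B_1}|(Dv)^{-1}|^p\det Dv\dd x<\infty.$$
Ball's global invertibility theorem \cite[Theorem 2]{Ball81} applies to any map with these three properties, for $p>3$, which agrees on the boundary with a homeomorphism onto a Lipschitz domain. It shows that $v$ is a homeomorphism of $\overline{B_1}$ onto $\overline{\Omega^*}$, and that $\tilde v=v^{-1}$ lies in $\WW^{1,p}(\Omega^*;\R^3)$ with $D\tilde v=(Dv)^{-1}\circ\tilde v$ almost everywhere. In particular $\tilde v=\tilde y$ on $\p\Omega^*$. Changing variables and using Proposition \ref{prop minimal}, we obtain
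\begin{align*}
\int_{B_1}W^*(Dv)\dd x&=\int_{\Omega^*}W(D\tilde v^T)\dd x\ge\int_{\Omega^*}W_0(D\tilde v^T)\dd x\\
&\ge\int_{\Omega^*}W_0(D\tilde y^T)\dd x+c\int_{\Omega^*}|D\tilde v-D\tilde y|^p\dd x\\
&=\int_{B_1}W^*(Dy)\dd x+c\int_{\Omega^*}|D\tilde v-D\tilde y|^p\dd x.
\end{align*}
So $y$ is the unique minimiser for the energy $W^*$.
\end{proof}

In all three cases $u$ stays bounded in $C^2(S^2)$ and $\eta\to0$ as $\ep\to0$. The boundary values of $y$ therefore converge to the identity in $C^2(\p B_1)$, as claimed in the introduction.

\section{AI Declaration}
The results and the text of this paper were produced by an AI system. The proofs do not rely on any computer calculation.

\begin{thebibliography}{99}

\bibitem{Ball77}
J.~M.~Ball, \emph{Convexity conditions and existence theorems in nonlinear elasticity}, Arch. Ration. Mech. Anal. \textbf{63} (1977), 337--403.

\bibitem{Ball81}
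J.~M.~Ball, \emph{Global invertibility of Sobolev functions and the interpenetration of matter}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{88} (1981), 315--328.

\bibitem{Ball82}
J.~M.~Ball, \emph{Discontinuous equilibrium solutions and cavitation in nonlinear elasticity}, Philos. Trans. Roy. Soc. London Ser. A \textbf{306} (1982), 557--611.

\bibitem{Ball02}
J.~M.~Ball, \emph{Some open problems in elasticity}, in Geometry, Mechanics, and Dynamics, Springer, New York, 2002, 3--59.

\bibitem{BOP}
P.~Bauman, N.~C.~Owen, and D.~Phillips, \emph{Maximal smoothness of solutions to certain Euler--Lagrange equations from nonlinear elasticity}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{119} (1991), 241--263.

\bibitem{DKZ}
G.~Dolzmann, J.~Kristensen, and K.~Zhang, \emph{BMO and uniform estimates for multi-well problems}, Manuscripta Math. \textbf{140} (2013), 83--114.

\bibitem{DN}
A.~Douglis and L.~Nirenberg, \emph{Interior estimates for elliptic systems of partial differential equations}, Comm. Pure Appl. Math. \textbf{8} (1955), 503--538.

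\bibitem{FHM}
M.~Foss, W.~J.~Hrusa, and V.~J.~Mizel, \emph{The Lavrentiev gap phenomenon in nonlinear elasticity}, Arch. Ration. Mech. Anal. \textbf{167} (2003), 337--365.

\bibitem{FS}
M.~Fuchs and G.~Seregin, \emph{Variational Methods for Problems from Plasticity Theory and for Generalized Newtonian Fluids}, Lecture Notes in Mathematics, vol.~1749, Springer, Berlin, 2000.

\bibitem{Galdi}
G.~P.~Galdi, \emph{An Introduction to the Mathematical Theory of the Navier--Stokes Equations: Steady-State Problems}, 2nd ed., Springer, New York, 2011.

\bibitem{GT}
A.~Guerra and R.~Tione, \emph{A singular minimizer of a smooth strongly polyconvex functional in two dimensions}, Preprint (2026), arXiv:2609.32404.

\bibitem{Hormander}
L.~H\"ormander, \emph{The Analysis of Linear Partial Differential Operators III}, Springer, Berlin, 1985.

\bibitem{MS}
C.~Mooney and O.~Savin, \emph{Some singular minimizers in low dimensions in the calculus of variations}, Arch. Ration. Mech. Anal. \textbf{221} (2016), 1--22.

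\bibitem{Necas}
J.~Ne\v cas, \emph{Example of an irregular solution to a nonlinear elliptic system with analytic coefficients and conditions for regularity}, in Theory of Nonlinear Operators, Akademie-Verlag, Berlin, 1977, 197--206.

\bibitem{Strong}
A.~Strong, \emph{Regularity of minimisers for the $p$-distance functional}, Preprint (2026), arXiv:2611.14450.

\bibitem{SY}
V.~\v Sver\'ak and X.~Yan, \emph{Non-Lipschitz minimizers of smooth uniformly convex functionals}, Proc. Natl. Acad. Sci. USA \textbf{99} (2002), 15269--15276.

\bibitem{Zhang}
K.~Zhang, \emph{Energy minimizers in nonlinear elastostatics and the implicit function theorem}, Arch. Ration. Mech. Anal. \textbf{114} (1991), 95--117.

\end{thebibliography}
\end{document}
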